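# Sharp bounds for the obstructions to splitting vector bundles, and a counterexample in odd rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of finite 2-cohomological dimension, Asok and Fasel showed that finitely many characteristic classes decide whether a rank $d$ bundle on a smooth affine $d$-fold has a trivial summand. We extend their theorem to fields of finite *virtual* 2-cohomological dimension, such as $\mathbb Q$. We determine the exact number of classes needed, except in one borderline case. We also construct bundles of every odd rank $d\ge3$ on smooth affine $d$-folds over $\mathbb Q$ with $c_d=0$ and no trivial summand. This answers a question of Bhatwadekar and Sridharan in the negative.

## 1. Introduction

Throughout, $k$ is a perfect field of characteristic $\ne2$. A *$d$-fold* is a $k$-scheme of finite type and pure dimension $d\ge2$, not necessarily geometrically connected. A vector bundle *splits* if it has a trivial summand of rank one.

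A rank $d$ bundle $E$ on a smooth affine $d$-fold $X$ splits if and only if its Euler class $e(E)\in\widetilde{CH}^d(X,\det E^\vee)$ vanishes ([Mo, Ch. 8], [AF16]; see [AF15, §4.2]). Filter this group by letting $F^0$ be the whole group and $F^n$, for $n\ge1$, the image of $H^d(X,\mathbf I^{d+n}(\det E^\vee))$. If $e(E)\in F^n$, let $\Psi^n(E)$ be its class in $F^n/F^{n+1}$. Thus $\Psi^0(E)$ is the top Chern class.

### Previous results

* If $k$ is algebraically closed, $E$ splits if and only if $c_d(E)=0$ (Murthy [Mu]).
* If $\mathrm{cd}_2(k)=s<\infty$, then $E$ splits if and only if $c_d(E)=0$ and $\Psi^n(E)=0$ for $n\le s-1$ (Asok–Fasel [AF15]). The hypothesis excludes all formally real fields.
* The case of $\mathbb R$, and of real closed fields, is settled by Bhatwadekar–Das–Mandal [BDM], Bhatwadekar–Sane [BSa] and Asok–Fasel–Lerbet [AFL]. There $c_d(E)=0$ suffices when $d$ is odd.
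* For even $d$, tangent bundles of affine quadrics show that $c_d(E)=0$ does not suffice; see Ananyevskiy–Fasel [AnF] for recent results.

Bhatwadekar and Sridharan asked whether vanishing of the top Chern class always suffices for odd $d$ [BS, Question 7.12]. Hornbostel and Wendt proved special cases and considered a positive answer likely [HW, §§1, 9], whereas [AF15] considered it unlikely. To my knowledge the question has remained open.

### New results

Put $\mathrm{vcd}(k)=\mathrm{cd}_2\,k(i)$, where $i=\sqrt{-1}$. The *stability index* $\mathrm{st}(F)$ of a field $F$ is the least $r\ge0$ such that every continuous function from the space of orderings of $F$ to $2^r\mathbb Z$ is the signature of a quadratic form. It is zero exactly when $F$ has at most one ordering. Define
$$\sigma(k)=\sup_{[k':k]<\infty}\mathrm{st}(k'),\qquad m(k)=\max\{\mathrm{vcd}(k)-1,\ \sigma(k)\}.$$
One has $\sigma(k)\le\mathrm{vcd}(k)$; see §2.2. For example:

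* $m(k)=\max\{\mathrm{cd}_2(k)-1,0\}$ if $k$ is not formally real;
* $m(k)=1$ for every number field;
* $m(\mathbb R(t_1,\dots,t_s))=s$.

**Theorem A.** *Suppose $\mathrm{vcd}(k)<\infty$. For a rank $d$ bundle $E$ on a smooth affine $d$-fold over $k$, the following are equivalent.*

1. *$E$ splits.*
2. *$\Psi^n(E)=0$ for all $n\ge0$.*
3. *$\Psi^n(E)=0$ for $0\le n\le m(k)$, and $E_R$ splits for every real closure $R$ of $k$.*

*If $d$ is odd, the condition on real closures can be omitted.*

**Theorem B.** *Let $b,c\in k^\times$ be such that neither $b$ nor $-b$ is a norm from $k(\sqrt c)$. For every $d\ge3$ there are a smooth, geometrically connected affine $d$-fold over $k$ and a direct sum $E$ of $d$ line bundles on it with*
$$\det E\cong\mathcal O,\qquad c_d(E)=0,\qquad \Psi^1(E)\neq0 .$$
*In particular, $E$ does not split.*

One may take $(k,b,c)=(\mathbb Q,3,-1)$, $(\mathbb R(t),t,-1)$ or $(\mathbb C(t_1,t_2),t_1,t_2)$. The question in [BS] is phrased using the weak Euler class group. For these varieties that group equals $CH^d$ [AF22, §3.2], so Theorem B answers the question in its original form.

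**Theorem C.** *Let $d\ge2$ and $1\le n\le m(k)$, where $m(k)=\infty$ is allowed. If $d$ is odd, assume that $n=1$ or $n<\mathrm{vcd}(k)$. Then there is a rank $d$ bundle $E$ on a smooth affine $d$-fold over $k$ that splits over every real closure of $k$ and satisfies*
$$\Psi^0(E)=\dots=\Psi^{n-1}(E)=0,\qquad\Psi^n(E)\ne0 .$$

So the Asok–Fasel bound is optimal for every field to which it applies and every $d\ge2$. The bound $m(k)$ of Theorem A is optimal for all $k$ and $d$, except possibly when $d$ is odd and $\sigma(k)=\mathrm{vcd}(k)\ge2$. In that case the optimal bound is $m(k)$ or $m(k)-1$, and I do not determine which.

Theorems A and C together classify the fields for which the Bhatwadekar–Sridharan question has a positive answer.

**Corollary D.** *Fix an odd $d\ge3$. The condition $c_d(E)=0$ implies splitting for all rank $d$ bundles on smooth affine $d$-folds over $k$ if and only if $\mathrm{vcd}(k)\le1$ and no finite extension of $k$ has two distinct orderings.*

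## 2. Preliminaries

### 2.1. Quadratic zero-cycles

Let $V$ be a separated $k$-scheme of finite type with a line bundle $N$. Pull-backs of $N$ are again written $N$. Put
$$Z(V,N)=\bigoplus_{p\text{ closed}}GW(k(p),N_p).$$
This group is generated by cycles $\langle v\rangle[p]$ with $0\ne v\in N_p$. It is covariant for all morphisms, through the trace transfers $\mathrm{Tr}$.

Let $A(V,N)$ be its quotient by all $f_*\partial\beta$, where $f:\Gamma\to V$ is a finite morphism from a smooth connected curve and $\beta\in K_1^{MW}(k(\Gamma),\omega_\Gamma\otimes N)$. Replacing $GW$ and $K_1^{MW}$ by $I^n$ and $I^{n+1}$ defines groups $M_n(V,N)$ for $n\ge0$. For $n\ge1$, let $F^n$ be the image of $M_n$ in $A$.

Write $h=\langle1,-1\rangle$. We use the following standard facts ([Fa], [Fe], [Mo]).

* The groups depend on $N$ only modulo squares. If $V$ is smooth of dimension $d$, then $A(V,N)=\widetilde{CH}^d(V,\omega_V\otimes N)$ and $M_n(V,N)=H^d(V,\mathbf I^{d+n}(\omega_V\otimes N))$.
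* $A/F^1=CH_0(V)$, $hF^1=0$, and $A/hA=M_0$.
* $A$ is covariant for proper maps. For $V$ proper there is therefore a degree $A(V,\mathcal O)\to GW(k)$. It is an isomorphism for $V=\mathbb P^1$.
* For $D\subset V$ closed, $A(V\setminus D,N)$ is the quotient of $A(V,N)$ by the cycles supported on $D$.
* Euler classes are multiplicative, and they are sums of local indices of sections with isolated zeros. A rational zero with ideal $(t_1^2,t_2,\dots,t_d)$ in local parameters has index $h$.

### 2.2. Quadratic forms

Write $\langle\!\langle a\rangle\!\rangle=\langle1,-a\rangle$. We use the Milnor conjectures [OVV]; in particular $I^{n+1}(F)=0$ if $\mathrm{cd}_2F\le n$. We also use the following.

**(Q1)** For $F'=F[t]/(t^2+1)$, this sequence is exact [EKM, §40]:
$$I^n(F')\xrightarrow{\mathrm{Tr}}I^n(F)\xrightarrow{2}I^{n+1}(F)\to I^{n+1}(F').$$

**(Q2)** Transfers preserve $I^n$ (Arason). The signature of $\mathrm{Tr}\,q$ at an ordering is the sum of the signatures of $q$ at its extensions (Knebusch). A Witt class with zero signatures is killed by a power of $2$ (Pfister).

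**(Q3)** If $r\ge\mathrm{st}(F)$, every continuous function from the orderings of $F$ to $2^r\mathbb Z$ is the signature of an element of $I^r(F)$ (Bröcker [Br]).

For any continuous integer-valued function $\varphi$ on the orderings, $2^n\varphi$ is the signature of an element of $I^n$ when $n$ is large. By (Q1), $I^{n+1}=2I^n$ for $n\ge\mathrm{vcd}(F)$. Hence $\mathrm{st}(F)\le\mathrm{vcd}(F)$.

### 2.3. Two constructions

The first lemma adapts Mohan Kumar's iterated binary forms [MK].

**Lemma 1.** *Let $Y$ be a projective $k$-scheme and $D\subset Y$ a closed subset. Fix one of the following properties of closed points $p$.*

1. *Given a finite extension $l\ne k$: the field $k(p)$ contains a copy of $l$.*
2. *Given a nonsquare $c\in k^\times$ and a line bundle $T$ with an isomorphism $\mu:T^{\otimes2}\cong\mathcal O$: the element $c$ is a square in $k(p)$, and $\mu(v^2)=1$ for some $v\in T_p$.*

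*Then some section $f$ of an ample line bundle vanishes on $D$, and all its zeros outside $D$ have that property. In particular, $\{f\ne0\}$ is affine and contains all rational points outside $D$.*

*Proof.* In case 1, put $T=\mathcal O$ and let $\Phi(f,g)$ be the homogenized minimal polynomial of a primitive element of $l$. In case 2, put
$$\Phi(f,g)=(f^2-(1+c)g^2)^2-4cg^4 .$$
Let $e=\deg\Phi$. If $f$ and $g$ are sections of $L$ and $L\otimes T$, then $\Phi(f,g)$ is a section of $L^e$, using $\mu$ in case 2.

At a zero $p$ of $\Phi(f,g)$, either $f(p)=g(p)=0$ or $p$ has the required property. This is clear in case 1. In case 2, suppose $g(p)\neq0$. Then $\lambda=(f^2-(1+c)g^2)/(2g^2)\in k(p)$ satisfies $\lambda^2=c$ and $f^2=(1+\lambda)^2g^2$, so we can take $v=(1+\lambda)g/f$.

Choose $L$ very ample with $\mathcal I_D\otimes L\otimes T$ globally generated. List all pairs $(u_j,w_j)$, $0\le j\le r$, of basis elements of $H^0(\mathcal I_D\otimes L\otimes T)$ and $H^0(L)$. The sections $g_j=u_jw_j^{e^j-1}$ have common zero set $D$. Put $f_0=0$ and $f_{j+1}=\Phi(f_j,g_j)$. Then $f=f_{r+1}$ works. ∎

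**Lemma 2.** *Let $Y$ be a smooth quasi-projective surface and $L$ a line bundle with $H^2(Y,L^{-1})=0$. Let $N\equiv\omega_Y\otimes L$ modulo squares, and let $\iota:Y\to Y\times(\mathbb P^1)^{d-2}$ be the zero section. Suppose $\alpha\in A(Y,N)$ satisfies one of the following.*

1. *$\alpha=h\langle v\rangle[p]$ for a rational point $p$.*
2. *$\alpha$ is a sum of rank one forms at distinct rational points, and $d$ is even.*

*Then $\iota_*\alpha$ is the Euler class of a rank $d$ bundle, up to a factor $\langle\pm1\rangle$.*

*Proof.* Since $H^2(Y,L^{-1})=0$, Serre's construction applies. Any finite local complete intersection $D\subset Y$, with any isomorphism $\det\mathcal N_D\cong L|_D$, arises from a section of a rank two bundle with determinant $L$. This proves both cases for $d=2$.

It also gives a rank two bundle on $(\mathbb P^1)^2$ with trivial determinant and Euler class $[(0,0)]$. Taking exterior direct sums proves both cases for even $d$. For odd $d$, start from $\langle v\rangle[p]$ in dimension $d-1$ and add $\mathcal O_{\mathbb P^1}(2)$, whose Euler class is $h[0]$. ∎

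## 3. Proof of Theorem A

Let $X$ be a smooth affine $d$-fold with a line bundle $N$, which we drop from the notation. We use the following vanishing theorem [AF14, Propositions 5.1 and 5.2]:
$$M_n(X)=0\quad\text{for } n\ge\mathrm{cd}_2(k).\tag{1}$$
If $k$ is not formally real, then $\mathrm{cd}_2(k)=\mathrm{vcd}(k)$ by Serre's theorem, and (1) proves Theorem A as in [AF15].

So assume $k$ is formally real. Put $s=\mathrm{vcd}(k)$ and $m=m(k)$. Let $\rho:M_n\to M_{n+1}$ be multiplication by $\langle1,1\rangle\in I(k)$.

**Lemma 3.** *The map $\rho:M_n(X)\to M_{n+1}(X)$ is bijective for $n\ge s$.*

*Proof.* By (Q1), multiplication by $2$ maps $I^n(k(p))$ onto $I^{n+1}(k(p))$ for closed points $p$. It also maps $I^{n+1}(k(\Gamma))$ onto $I^{n+2}(k(\Gamma))$ for curves $\Gamma$. So $\rho$ is surjective on both generators and relations.

An element of $\ker\rho$ is therefore represented by a cycle whose coefficients are killed by $2$. By (Q1) it is a transfer from $M_n(X_{k(i)})$, and this group vanishes by (1). ∎

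The next lemma is essentially known ([BDM], [BSa], [AFL]). We include a short proof.

**Lemma 4.** *If $k=R$ is real closed, then $F^1A(X)$ is torsion-free and $\bigcap_nF^n=0$.*

*Proof.* We first show that $M_1$ is a direct sum of copies of $\mathbb Z$ and $\mathbb Z/2$. It has one generator $e_p$ for each $p\in X(R)$. A relation comes from some $q\otimes\tau$, where $q\in I^2(R(\Gamma))$ and $\tau$ is a nonzero rational section of $\omega_\Gamma\otimes N$.

Remove finitely many points from $\Gamma(R)$ to obtain open intervals $J$ on which $q$ has constant signature and $\tau$ has no zero or pole. Since $\mathrm{st}(R(\Gamma))\le1$, there is $q_J\in I^2$ with signature $4$ on $J$ and $0$ on the other intervals.

Up to sign, the residue at a real point is half the sum or difference of the signatures on its two sides. Hence $\partial(q\otimes\tau)$ is an integral combination of the $\partial(q_J\otimes\tau)$. Each of these has the form $\pm e_p\pm e_{p'}$, with a term omitted for an endpoint at infinity. Such relations split $M_1$ into cyclic summands, in which the only possible further relations are $e_p=0$ and $2e_p=0$. This proves the claim. By Lemma 3 it also holds for $M_0$.

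Next, $F^1\to M_0=A/hA$ is injective. Indeed, if $h\beta\in F^1$, the image of $\beta$ in $CH_0(X)$ is 2-torsion. The group $A(X_{R(i)})=CH_0(X_{R(i)})$ is torsion-free, by Roitman's theorem for smooth affine varieties of dimension at least two (see [Mu]). So $h\beta=\mathrm{Tr}(\beta_{R(i)})=0$.

By Lemma 3, the image of $F^n$ in $M_0$ is $2^nM_0$. Thus $F^n\cong2^nM_0$ for $n\ge1$, and both assertions follow. ∎

**Proposition 5.** *Let $\alpha\in F^{m+1}A(X)$. If $\alpha_R=0$ for every real closure $R$ of $k$, then $\alpha=0$.*

*Proof.* Lift $\alpha$ to $y\in M_{m+1}(X)$. For each $R$, Lemma 3 gives $y_R=\rho^my'$ with $y'\in M_1(X_R)$. The image of $y'$ in $F^1A(X_R)$ is killed by $2^m$, so it is zero by Lemma 4.

These facts descend to a finite extension $l\subset R$ of $k$. That is, some $y'\in M_1(X_l)$ maps to zero in $A(X_l)$ and satisfies $\rho^my'=y_l$.

Restriction of orderings from $l$ to $k$ is a local homeomorphism of profinite spaces. By compactness there are finitely many such pairs $(l_j,y_j')$ and clopen sets $U_j$ of orderings of $l_j$ such that $\coprod U_j$ maps bijectively onto the orderings of $k$.

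By (Q3), choose $q_j\in I^m(l_j)$ with signature $2^m$ on $U_j$ and $0$ elsewhere. Put
$$z=\sum_j\mathrm{Tr}_{l_j/k}(q_jy'_j)\in M_{m+1}(X).$$
Then $z$ maps to zero in $A(X)$. The projection formula gives $\rho^mz=\big(\sum_j\mathrm{Tr}\,q_j\big)y$.

By (Q2), the element $\sum_j\mathrm{Tr}\,q_j-2^m\in I^m(k)$ is killed by some $2^r$. Hence $\rho^{m+r}z=\rho^{m+r}y$. Since $m+1\ge s$, Lemma 3 gives $z=y$. So $\alpha=0$. ∎

We can now prove Theorem A. Condition 1 clearly implies condition 2. Lemma 4 shows that 2 implies 3, and Proposition 5 shows that 3 implies 1.

Suppose finally that $d$ is odd and $c_d(E)=0$. The automorphism $-1$ of $E$ has determinant $-1$, so $\langle-1\rangle e(E)=e(E)$. Thus $2e(E)=he(E)=0$, because $e(E)\in F^1$. By Lemma 4, $e(E_R)=0$ for every $R$. This last argument does not use $\mathrm{vcd}(k)<\infty$. ∎

## 4. Proof of Theorem B

We construct an Euler class $h\zeta\neq0$ where $\zeta$ lifts a 2-torsion zero-cycle. The topological analogue is a non-split extension in cohomotopy, of the kind studied by Larmore and Thomas [LT].

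### 4.1. An invariant modulo fourth powers

Let $C$ be the elliptic curve $y^2=x^3+bx$, with origin $\infty$ and 2-torsion point $P=(0,0)$. Let $N=\mathcal O(P-\infty)$, with a rational section $\tau$ of divisor $P-\infty$. Define $\mu:N^{\otimes2}\cong\mathcal O$ by $\mu(\tau^2)=x$. The local generators $v_P=\tau/y$ and $v_\infty=\tau x/y$ satisfy
$$\mu(v_P^2)(P)=b^{-1},\qquad\mu(v_\infty^2)(\infty)=1.\tag{2}$$

For a closed point $p$, an element $q\in GW(k(p))$ and $0\ne v\in N_p$, put
$$\phi(q\langle v\rangle[p])=\det(\mathrm{Tr}_{k(p)/k}\,q)^2\cdot\mathrm{Nm}_{k(p)/k}(\mu(v^2))^{\operatorname{rk}q}\ \in k^\times/k^{\times4}.\tag{3}$$
Recall that $\det\mathrm{Tr}\,q=\mathrm{Nm}(\det q)\,(\det\mathrm{Tr}\langle1\rangle)^{\operatorname{rk}q}$. So (3) takes the same value on $(q,uv)$ and $(q\langle u\rangle,v)$, and it defines a homomorphism on $Z(C,N)$. By transitivity of traces and norms, the same formula computes $\phi$ of the push-forward of a cycle from any scheme over $C$.

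**Lemma 6.** *The map $\phi$ factors through $A(C,N)/F^2$.*

*Proof.* Transfers preserve $I^2$, so $\phi$ kills cycles with coefficients in $I^2$.

Let $\omega$ be a nowhere vanishing differential on $C$. The group $K_1^{MW}(k(C))$ is additively generated by symbols $[f]$. So it suffices to treat the boundary of $\beta=[f]\otimes\omega\otimes\tau$.

At a closed point $p$ with uniformizer $t$, write $f=ut^e$ and $\tau=t^rv$, where $u$ is a unit and $v$ is a local generator of $N$. Put $q_p=\partial_p([f]\otimes\omega)\in GW(k(p))$. It has rank $e$.

Since $\langle t^r\rangle[f]=[f]+\eta[t^r][f]$, we have $\partial_p\beta=(q_p+q'_p)\langle v\rangle$, where $q_p'$ has rank zero. The determinant of $q'_p$ is the tame symbol of $\{t^r,f\}$, which is $\pm u(p)^r$ modulo squares. Therefore, modulo fourth powers,
$$\phi(\partial_p\beta)=\det(\mathrm{Tr}\,q_p)^2\cdot\mathrm{Nm}\big(u(p)^{-2r}\mu(v^2)(p)^e\big).$$

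The product over $p$ of the first factors is trivial, because $\sum_p\mathrm{Tr}\,q_p$ is the degree of a boundary and so vanishes in $GW(k)$. Since $x=t^{2r}\mu(v^2)$, the argument of the norm is the tame symbol of $\{x,f\}$ at $p$. The product of the second factors is therefore trivial by Weil reciprocity. ∎

### 4.2. The bundle

Let $S=\mathbb P(\mathcal O\oplus N)\to C$, and let $\Sigma\subset S$ be a section with normal bundle $N$. By adjunction, $\omega_S\cong N(-2\Sigma)$. Put
$$\bar X=S\times(\mathbb P^1)^{d-2}.$$
Then $\omega_{\bar X}\equiv N$ modulo squares, so $\widetilde{CH}^d(\bar X)\cong A(\bar X,N)$.

Let $H_j$ be the pull-back of the point $0$ from the $j$-th factor $\mathbb P^1$. Let $D_0$ be the pull-back of $\Sigma$, let $D_1=2H_1$, and let $D_j=H_j$ for $2\le j\le d-2$. Define
$$E=\mathcal O(D_0)\oplus\dots\oplus\mathcal O(D_{d-2})\oplus\mathcal O(-D_0-\dots-D_{d-2}).$$
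This bundle has rank $d$ and trivial determinant.

The transverse intersection $D_0\cap H_1\cap\dots\cap H_{d-2}$ is a copy of $C$. The last summand of $E$ restricts on it to $N^{-1}\cong N$. Let $z\in CH_0(\bar X)$ be the class of $P-\infty$ on this curve. Then
$$c_d(E)=2z=0 .$$

Since $e(\mathcal O_{\mathbb P^1}(2))=h[0]$, multiplicativity gives $e(E)=h\zeta$ for a lift $\zeta$ of $z$. As $hF^1=0$, any lift may be used. So $e(E)$ pushes forward to $h\langle v_P\rangle[P]-h\langle v_\infty\rangle[\infty]$ in $A(C,N)$. By (2) and (3),
$$\phi(e(E))=b^{-2}.\tag{4}$$

### 4.3. The affine open subset

Put $K=k(\sqrt c)$ and $G=\mathrm{Nm}(K^\times)$. Let $G^2=\{g^2:g\in G\}$, which contains $k^{\times4}$. Apply Lemma 1(2) to $\bar X$ with $D=\emptyset$ and $T=N$. Let $X$ be the resulting affine open subset. It contains $\bar X(k)$, so it is nonempty.

Let $p$ be a closed point outside $X$. Then $K\subset k(p)$, and we can choose $v\in N_p$ with $\mu(v^2)=1$. Hence
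$$\phi(q\langle v\rangle[p])=\det(\mathrm{Tr}_{K/k}\,q')^2,\qquad q'=\mathrm{Tr}_{k(p)/K}\,q .$$
For $u\in K^\times$ we have $\det\mathrm{Tr}_{K/k}\langle u\rangle=c\,\mathrm{Nm}(u)=-\mathrm{Nm}(u\sqrt c)$ modulo squares. So $\phi$ takes values in $G^2$ on cycles supported outside $X$. It therefore induces a homomorphism
$$A(X,N)/F^2\longrightarrow k^\times/G^2 .$$

The hypothesis $\pm b\notin G$ says exactly that $b^2\notin G^2$. By (4), $e(E|_X)\notin F^2$. Since $c_d(E|_X)=0$, this proves Theorem B. ∎

If $m(k)\ge1$, the hypothesis of Theorem B holds over some finite extension of $k$:

* If $\mathrm{vcd}(k)\ge2$, some finite extension of $k(i)$ has a nonsplit quaternion algebra $(b,c)$.
* If $\sigma(k)\ge1$, some finite extension has an element $b$ taking both signs, and we take $c=-1$.

Together with the last paragraph of §3, this proves Theorem C for $n=1$ and odd $d$.

## 5. Proof of Theorem C when $n<\mathrm{vcd}(k)$

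An example over a finite extension of $k$ is also an example over $k$. We may therefore assume that $i\in k$ and, by the Milnor conjectures, that there are Pfister forms
$$\pi=\langle\!\langle a_1,\dots,a_{n-1}\rangle\!\rangle,\qquad\varpi=\pi\langle\!\langle a,c\rangle\!\rangle\notin I^{n+2}(k).$$
Here $\pi=1$ if $n=1$. The field $k$ is then infinite, and $2W(k)=0$. The condition on real closures will be automatic: the base changes have no real points, so their $F^1$ vanishes.

Put $K=k(\sqrt c)$, $\gamma=\sqrt{-c}\in K$ and $\xi=\pi\langle\!\langle a,\gamma\rangle\!\rangle\in I^{n+1}(K)$. Since $\gamma$ has trace zero and $\mathrm{Tr}\langle1\rangle=\langle2,2c\rangle$, we have
$$\mathrm{Nm}\,\gamma=c,\qquad\mathrm{Tr}\langle\gamma\rangle=h,\qquad\mathrm{Tr}\,\xi\equiv\varpi\pmod{I^{n+2}}.\tag{5}$$

We shall build a surface with a rational point $x$, a point $y$ with residue field $K$, and a quadratic form $w$ such that $w(y)=\xi$ and $\langle\gamma\rangle[y]-h[x]\in F^n$. After deleting $y$, the class $h[x]$ lies in $F^n$. The form $w$ will show that it does not lie in $F^{n+1}$.

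### Step 1. Relations on tori

Let $T$ be a split torus over $F=k$ or $K$. Call a cycle in $Z(T,\mathcal O)$ *null-homotopic*, written $\sim0$, if it equals $\zeta_1-\zeta_0$ for a finite Milnor–Witt correspondence $\zeta$ from $\mathbb A^1_F$ to $T$. These cycles form a $GW(F)$-module. Write $(p)$ for the cycle of a rational point $p$.

Calmès and Fasel [CF] prove that the reduced groups of cycles on $\mathbb G_m^{\wedge r}$ modulo homotopy are the groups $K_r^{MW}(F)$. The identification respects products and the $GW(F)$-action, and $(u)-(1)$ corresponds to $[u]$. The identities $[uv]=[u]+\langle u\rangle[v]$ and $[a][-a]=0$ therefore give
$$(uv)-(u)-(v)+(1)\sim(\langle u\rangle-1)\big((v)-(1)\big),\tag{6}$$
$$(a,-a)-(a,1)-(1,-a)+(1,1)\sim0.\tag{7}$$
Moreover, on $\mathbb G_{m,k}$ there is a cycle $\epsilon$ with coefficients in $I$ such that
$$\mathrm{Tr}_{K/k}\Big(\langle\gamma\rangle\big((\gamma)-(1)\big)\Big)\sim(c)-(1)+\epsilon.\tag{8}$$
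Indeed, the left side and $(c)-(1)$ both have degree zero. By (5), their classes in $K_1^{MW}(k)$ have the same image in $k^\times$. So they differ by an element of $\eta K_2^{MW}(k)=I(k)K_1^{MW}(k)$.

### Step 2. A singular model

Consider the following tori with quadratic forms $w$:

* $T_0=\mathbb G_{m,k}$, with $w=\langle t\rangle\langle\!\langle a\rangle\!\rangle\perp\langle\!\langle ac\rangle\!\rangle$;
* for constant forms $\chi_1,\chi_2$ of even rank over $K$, the torus $T(\chi_1,\chi_2)=\mathbb G_{m,K}^2$, with $w=\langle\!\langle t_1\rangle\!\rangle\chi_1\perp\langle\!\langle t_2\rangle\!\rangle\chi_2$.

We use only the finitely many tori, and the finitely many points on them, that occur in the calculation below. Add hyperbolic planes so that all the forms have the same rank. Regard each form as taking values in a trivialized line bundle $N$. Now make two kinds of identifications.

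(a) On $T_0$ we have $w(c)\cong\langle a\rangle w(1)$, since both have Witt class $\langle1,c\rangle$. Identify the points $1$ and $c$, glue $N$ by the scalar $a$, and glue $w$ by this similitude. Call the resulting rational point $x$, and trivialize $N_x$ using the point $1$. Then
$$(c)-(1)=(\langle a\rangle-1)[x].\tag{9}$$

(b) Identify the chosen $K$-points at which $w$ has the same class $\psi\in W(K)$. Do this by isometries that respect the trivializations of $N$, and call the resulting $K$-point $p_\psi$. Include $1\in T_0(K)$, where $\psi=0$, and $\gamma\in T_0(K)$, where $\psi=\langle\!\langle a,\gamma\rangle\!\rangle$.

Pinching and Milnor patching give an affine $k$-scheme $V$ of finite type, with a line bundle $N$ and a nondegenerate $N$-valued form $w$. The point $p_0$ lies over $x$. Since $\xi\ne0$ by (5), the point $p_\xi$ is a closed point $y$ with residue field $K$. On $V$ and $V_K$, let $\sim$ mean equality modulo images of null-homotopic cycles on tori.

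Put $\delta(\psi)=(p_\psi)-(p_0)\in Z(V_K,N)$. Relation (7) on $T(\chi_1,\chi_2)$ reads
$$\delta\big(\langle\!\langle a\rangle\!\rangle(\chi_1+\chi_2)\big)\sim\delta(\langle\!\langle a\rangle\!\rangle\chi_1)+\delta(\langle\!\langle a\rangle\!\rangle\chi_2).\tag{10}$$
Let $\chi$ be a multiple of $\langle\!\langle a\rangle\!\rangle$ and let $u\in k^\times$. Relation (6) on the subtorus $t_2=1$ of $T(\chi,0)$ gives
$$\delta(\langle\!\langle u\gamma\rangle\!\rangle\chi)-\delta(\langle\!\langle u\rangle\!\rangle\chi)-\delta(\langle\!\langle\gamma\rangle\!\rangle\chi)\sim(\langle u\rangle-1)\,\delta(\langle\!\langle\gamma\rangle\!\rangle\chi).$$
In $W(K)$ we have $\langle\!\langle u\gamma\rangle\!\rangle=\langle\!\langle u\rangle\!\rangle+\langle\!\langle\gamma\rangle\!\rangle+\langle\!\langle u,\gamma\rangle\!\rangle$. By (10), the left side above is therefore $\sim\delta(\langle\!\langle u,\gamma\rangle\!\rangle\chi)$. Applying this with $u=a_1,\dots,a_{n-1}$ in turn gives
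$$\delta(\xi)\sim\prod_{j=1}^{n-1}(\langle a_j\rangle-1)\cdot\big((\gamma)-(1)\big).$$
Multiply by $\langle\gamma\rangle$, push forward to $V$, and use (5), (8) and (9). We obtain a cycle $\beta$ with coefficients in $I^n$ such that
$$\langle\gamma\rangle[y]-h[x]-\beta\sim0.\tag{11}$$

### Step 3. A smooth neighbourhood and a splitting field

On each torus, the discriminant double cover of $w$ is isomorphic to the constant cover $-\times_kK$. Fix such isomorphisms. After composing the gluing maps with reflections where necessary, we may assume that they respect these isomorphisms. This does not affect Step 2. Over $\bar k$ we can then choose one of the two families of Lagrangians consistently on all of $V_{\bar k}$.

Choose a Lagrangian in this family at each glued point. On each torus over $\bar k$, the form $w$ is isometric to a constant split form. The finitely many Lagrangians prescribed on that torus lie in one component of the orthogonal Grassmannian, hence in a common big cell. That cell is an affine space, so interpolation extends them to a Lagrangian subbundle on the torus.

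These subbundles glue. As $V$ is affine, it follows that $w$ is hyperbolic on $V_l$ for some finite extension $l/k$. Enlarge $l$ to contain the biquadratic field $k(\sqrt a,\sqrt c)$. Then $4$ divides $[l:k]$.

Embed $V$ in an affine space. Vector bundles, nondegenerate forms and isometries lift to the henselization along $V$. So $V$ is closed in a smooth affine étale neighbourhood $U$ to which $(N,w)$ extends, with $w$ hyperbolic on $U_l$.

Call a closed point an *$l$-point* if its residue field contains a copy of $l$. Call a scheme *bounded* if it is open in a projective scheme whose remaining closed points are all $l$-points.

### Step 4. A bounded nodal curve

Let $B$ be the complement in $\mathbb P^1$ of a closed point with residue field $l$. It is affine and bounded. Choose a morphism $B\to\mathbb A^1$ sending $0$ to $0$ and $1$ to $1$.

Pull back to $B$, or to $B_K$, each correspondence $\zeta$ used in (11). The support $\Delta$ of the pull-back is finite over $B$. Since $[0]=[1]$ in $A(B,\mathcal O)$, intersecting with $\zeta$ gives $\zeta_0=\zeta_1$ in $A(\Delta,\mathcal O)$. The normalized components of $\Delta$ are finite over $B$, so they are bounded.

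We thus obtain smooth bounded curves $\Gamma_j$, morphisms $f_j:\Gamma_j\to V$, and elements $\beta_j\in K_1^{MW}(k(\Gamma_j),\omega\otimes N)$ with
$$\langle\gamma\rangle[y]-h[x]-\beta=\sum_jf_{j*}\partial\beta_j\quad\text{in }Z(V,N).\tag{12}$$

Let $S\subset V$ be the finite set consisting of $x$, $y$, the support of $\beta$, and the images of the supports of the $\partial\beta_j$. For each $v\in S$, take a line $\Lambda_v=\mathbb P^1_{k(v)}$ mapping to $v$. Glue each point $p$ in the support of $\partial\beta_j$ to a point of $\Lambda_{f_j(p)}$ with residue field $k(p)$, using distinct points each time. The result is a bounded nodal curve $\Gamma\to V$.

Choose a $k(v)$-point on each $\Lambda_v$ and call it $v$ again. In $A(\Lambda_v,N)$ we have $q[p]=(\mathrm{Tr}\,q)[v]$. So (12) gives
$$\langle\gamma\rangle[y]-h[x]\in F^nA(\Gamma,N).\tag{13}$$

### Step 5. A bounded smooth surface

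Let $\bar\Gamma$ be the projective nodal completion of $\Gamma$, and let $\bar U$ be a projective closure of $U$. Using the map to $\bar U$ and a projective embedding, embed $\bar\Gamma$ in $\bar Q=\bar U\times\mathbb P^M$. Put $Q=U\times\mathbb P^M$ and $D=\bar Q\setminus Q$. We may assume $e=\dim Q\ge3$.

Lemma 1(1) gives a section $f$ of an ample bundle $L$ on $\bar Q$ that vanishes on $\bar\Gamma$ and whose other zeros are $l$-points. Since $\Gamma$ is bounded, all zeros of $f$ on $D$ are $l$-points.

For $r\gg0$, let $\bar Y$ be cut out by $e-2$ sections $f^r+g_j$, where the $g_j\in H^0(\mathcal I_{\bar\Gamma\cup D}\otimes L^r)$ are general. Then $\bar Y\cap Q$ is a smooth surface, by the usual Bertini count (cf. [KA]). Indeed, failure of transversality at a given geometric point of $Q$ is a condition of codimension

* $e+1$ at a point off $\bar\Gamma$,
* $2$ at a smooth point of $\bar\Gamma$,
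* $1$ at a node.

Each codimension exceeds the dimension of the corresponding stratum.

Remove from $\bar Y\cap Q$ the finitely many points of $\bar\Gamma\setminus\Gamma$. We obtain a smooth surface $Y_0\to U$ containing $\Gamma$ as a closed subscheme. All closed points of $\bar Y\setminus Y_0$ are $l$-points, and (13) holds on $Y_0$.

Apply Lemma 1(1) to the closed subset $(\bar Y\setminus Y_0)\cup\{y\}$ of $\bar Y$. It gives an affine open $Y\subset Y_0$ whose complement has only $y$ and $l$-points as closed points. Then $x\in Y$ and
$$h[x]\in F^nA(Y,N).\tag{14}$$

### Step 6. Detection

Define $\Theta:Z(Y_0,N)\to\mathbb Z/4\oplus W(k)/I^{n+2}$ by
$$\Theta(q[p])=\big([k(p):k]\operatorname{rk}q,\ \ \mathrm{Tr}_{k(p)/k}(w(p)\,q)\big).$$
The product $w(p)q$ takes values in $N_p^{\otimes2}$, so it is an ordinary Witt class. By the choice of $l$, the map $\Theta$ kills cycles at $l$-points. Since $w$ has even rank, it also kills cycles with coefficients in $I^{n+1}$.

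We claim that $\Theta$ factors through $A(Y_0,N)$. Consider a relation $\partial\beta'$ on a smooth curve that is finite over $Y_0$. All points at infinity of this curve are $l$-points. Their degrees are divisible by $4$, so the first component of $\Theta(\partial\beta')$ vanishes. The completed function field at each such point contains $l$, so $w$ is hyperbolic there and the Witt class $w\beta'$ has no residue there. The second component is therefore the degree of a boundary on the complete curve, and it vanishes too.

By (5), $\Theta(q[y])=(\operatorname{rk}q)\,(2,\varpi)$. So $\Theta$ induces a homomorphism
$$A(Y,N)/F^{n+1}\longrightarrow\big(\mathbb Z/4\oplus W(k)/I^{n+2}\big)\big/\{0,(2,\varpi)\}.$$
It sends $h[x]$ to $(2,0)$. This element is nonzero because $\varpi\notin I^{n+2}$.

Finally, put $X=Y\times B^{d-2}$. It is smooth and affine, and the closed points of its complement in $Y\times(\mathbb P^1)^{d-2}$ are $l$-points. So push-forward to $Y$ followed by $\Theta$ is well defined on $A(X,N)/F^{n+1}$. Together with (14), this gives
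$$h[(x,0,\dots,0)]\in F^n\setminus F^{n+1}.$$
By Lemma 2(1), this class is the Euler class of a rank $d$ bundle on $X$. ∎

## 6. Proof of Theorem C in the remaining case

It remains to treat even $d$ and $n=\sigma(k)=\mathrm{vcd}(k)\ge1$. After a finite extension we may assume $\mathrm{st}(k)=n$.

Choose a continuous integer-valued function $\varphi$ on the orderings such that $2^{n-1}\varphi$ is not a signature. By (Q3), choose $\pi\in I^n(k)$ with signature $2^n\varphi$. Put $K=k(i)$, and let $J\subset W(K)$ be the image of the torsion subgroup of $W(k)$. The kernel of $W(k)\to W(K)$ is $2W(k)$, so the choice of $\varphi$ gives
$$\pi_K\notin J.\tag{15}$$

**The invariant.** Take $(C,N,\tau)$ as in §4.1 with $b=-1$, and put $\bar X=C\times(\mathbb P^1)^{d-1}$. In $C(K)$ we have $P=2\cdot(i,1-i)$. So there are a line bundle $M$ on $C_K$ and an isomorphism $M^{\otimes2}\cong N_K$. Base change and degree then give a homomorphism
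$$\theta:A(\bar X,N)\to A(\bar X_K,\mathcal O)\to W(K).$$
The line bundle $T=\mathrm{Nm}_{K/k}(M)\otimes N^{-1}$ inherits a trivialization $\mu_T$ of its square. Let $X\subset\bar X$ be the affine open subset given by Lemma 1(2) for $T$, $c=-1$ and $D=\emptyset$.

Let $p\notin X$ be a closed point, let $F=k(p)$, and let $0\ne v\in N_p$. Choose a generator $g$ of $M$ over $F\otimes_kK=F\times F$, and write $g^2=(\lambda_1,\lambda_2)v$. The value of $\mu_T$ on the square of $\mathrm{Nm}(g)\otimes v^{-1}$ is $\lambda_1\lambda_2$. By the choice of $X$, this is a square in $F$. Hence
$$\theta(\langle v\rangle[p])=\big(\mathrm{Tr}_{F/k}\langle\lambda_1\rangle\big)_K .$$
This lies in $J$ by (Q2), since $F$ is not formally real. So $\theta$ induces a map $A(X,N)\to W(K)/J$.

**The class.** Let $p_0=(\infty,0,\dots,0)$ and $\alpha=\pi\langle v_\infty\rangle[p_0]\in F^nA(X,N)$. Since $I^{n+1}(K)=0$, we have $\theta(\alpha)=\pi_K$. So $\alpha\ne0$ by (15).

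The coordinate $x$ is a square in the completion of $k(C)$ at $\infty$, and $-x$ is a square in the completion at $P$. The boundary of
$$\pi\langle1,x\rangle\otimes\omega\otimes\tau\in I^{n+1}(k(C),\omega_C\otimes N)$$
is therefore $2\pi\langle v_\infty\rangle[\infty]$, up to a rank one factor. Thus $2\alpha=0$. By Lemma 4, $\alpha_R=0$ for every real closure $R$. Proposition 5 now shows that $\alpha\notin F^{n+1}$.

**The bundle.** Since $X$ is affine, the line $\{\infty\}\times\mathbb P^1\times\{0\}$ contains a closed point outside $X$. If $r$ is a multiple of its degree, then $rh\langle v_\infty\rangle[p_0]=0$ on $X$. For a large such $r$, write $\pi+rh=\langle u_1,\dots,u_{2r}\rangle$ in $GW(k)$. Then, for distinct $t_j\in k$,
$$\alpha=\sum_j\langle u_jv_\infty\rangle[(\infty,t_j,0,\dots,0)]\quad\text{in }A(X,N).$$
Apply Lemma 2(2) with $Y=C\times\mathbb P^1$ and $L=N$, noting that $H^2(Y,N^{-1})=0$. Restriction to $X$ gives a rank $d$ bundle with Euler class $\langle\pm1\rangle\alpha$. This completes the proof of Theorem C. ∎

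## References

[AF14] A. Asok, J. Fasel, *A cohomological classification of vector bundles on smooth affine threefolds*, Duke Math. J. 163 (2014).

[AF15] A. Asok, J. Fasel, *Secondary characteristic classes and the Euler class*, Doc. Math., Extra Vol. Merkurjev (2015); arXiv:1307.6831.

[AF16] A. Asok, J. Fasel, *Comparing Euler classes*, Q. J. Math. 67 (2016).

[AF22] A. Asok, J. Fasel, *Euler class groups and motivic stable cohomotopy*, with an appendix by M. K. Das, J. Eur. Math. Soc. 24 (2022).

[AFL] A. Asok, J. Fasel, S. Lerbet, *Splitting vector bundles over real algebraic varieties*, arXiv:2511.15616.

[AnF] A. Ananyevskiy, J. Fasel, *The vector fields problem on smooth affine quadrics*, arXiv:2611.35285.

[BDM] S. M. Bhatwadekar, M. K. Das, S. Mandal, *Projective modules over smooth real affine varieties*, Invent. Math. 166 (2006).

[Br] L. Bröcker, *Zur Theorie der quadratischen Formen über formal reellen Körpern*, Math. Ann. 210 (1974).

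[BS] S. M. Bhatwadekar, R. Sridharan, *The Euler class group of a Noetherian ring*, Compositio Math. 122 (2000).

[BSa] S. M. Bhatwadekar, S. Sane, *Projective modules over smooth, affine varieties over real closed fields*, J. Algebra 323 (2010).

[CF] B. Calmès, J. Fasel, *A comparison theorem for Milnor–Witt motivic cohomology*, Chapter 5 of T. Bachmann et al., *Milnor–Witt Motives*, Mem. Amer. Math. Soc.; arXiv:2004.06634.

[EKM] R. Elman, N. Karpenko, A. Merkurjev, *The Algebraic and Geometric Theory of Quadratic Forms*, AMS, 2008.

[Fa] J. Fasel, *Groupes de Chow–Witt*, Mém. Soc. Math. Fr. 113 (2008); *Lectures on Chow–Witt groups*, arXiv:1911.08152.

[Fe] N. Feld, *Milnor–Witt cycle modules*, J. Pure Appl. Algebra 224 (2020).

[HW] J. Hornbostel, M. Wendt, *Chow–Witt rings of classifying spaces for symplectic and special linear groups*, J. Topol. 12 (2019).

[KA] S. Kleiman, A. Altman, *Bertini theorems for hypersurface sections containing a subscheme*, Comm. Algebra 7 (1979).

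[LT] L. Larmore, E. Thomas, *Group extensions and principal fibrations*, Math. Scand. 30 (1972).

[MK] N. Mohan Kumar, *Stably free modules*, Amer. J. Math. 107 (1985).

[Mo] F. Morel, *$\mathbb A^1$-Algebraic Topology over a Field*, Lecture Notes in Math. 2052, Springer, 2012.

[Mu] M. P. Murthy, *Zero cycles and projective modules*, Ann. of Math. 140 (1994).

[OVV] D. Orlov, A. Vishik, V. Voevodsky, *An exact sequence for $K^M_*/2$ with applications to quadratic forms*, Ann. of Math. 165 (2007).
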